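\documentclass{amsart}

\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}

\theoremstyle{definition}
\newtheorem{ex}[lem]{Example}
\newtheorem{dfn}[lem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\Os}{\mathcal{O}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Chow rings of non-split classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the Chow rings of the orthogonal group of an arbitrary quadratic form and of the isometry group of an arbitrary hermitian form over a quadratic extension or a quaternion algebra. They depend only on the difference between the rank and the Witt index. For forms over other division algebras we obtain the same description modulo transfers. We also compute the Chow ring of $PGL_1(A)$ modulo every prime for every central simple algebra $A$, and show that the Chow ring of a spinor group need not be finitely generated.
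\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The study of the Chow ring of a linear algebraic group goes back to Grothendieck~\cite{Gr}. For split groups it was continued by Marlin~\cite{Ma} and completed, modulo every prime, by Kac~\cite{Kac}. This computation underlies the $J$-invariant and its applications to motives of flag varieties~\cite{PSZ}. Much less is known for non-split groups, where Grothendieck's presentation by means of the variety of Borel subgroups is not available. Karpenko and Merkurjev~\cite{KM}, building on work of Suslin and Rost, treated $SL_1(D)$ for a division algebra $D$ of prime degree. Ananyevskiy and Geldhauser~\cite{AG} treated the quasi-split groups. We know of no computation in the literature that covers anisotropic orthogonal, unitary or symplectic groups of arbitrary rank.

In the present paper we solve this problem for the groups of quadratic and hermitian forms, with no assumption on the form. Let $k$ be a field of characteristic not $2$. Consider a non-degenerate form of rank $n\ge 1$ and Witt index $i$ which is either quadratic, or hermitian over a quadratic field extension, or hermitian over a quaternion division algebra. Set $m=n-i$. We prove (Theorem~\ref{thm:integral}) that, respectively,
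\begin{equation}\tag{*}
\begin{aligned}
\CH^*(SO(q))&=\Z[x_1,\ldots,x_{m-1}]/(2x_j,\;x_j^2-x_{2j}), &\quad& |x_j|=j,\\
\CH^*(SU(h))&=\Z[x_1,\ldots,x_{m-1}]/(2x_j,\;x_j^2), && |x_j|=2j+1,\\
\CH^*(Sp(h))&=\Z[x_0,\ldots,x_{m-1}]/(2x_j,\;x_j^2), && |x_j|=4j+3,
\end{aligned}
\end{equation}
where $|x_j|$ is the codimension and $x_j=0$ for $j\ge m$. Modulo $2$ these are the cohomology rings of the compact Lie groups $SO(m)$, $SU(m)$ and $Sp(m)$.

We work with forms over any division algebra $D$ with involution whose dimension is a power of $2$. In this generality we use the quotient $\Ch_D$ of the Chow ring modulo $2$ by the transfers from fields over which $D$ acquires zero divisors. Quotients of this kind were used in \cite[\S9]{KM}, \cite{Ka}, \cite{AG}, \cite{Vi} and \cite{LSZ}. Our main result (Theorem~\ref{thm:main}) computes $\Ch_D$ of the isometry group, and (*) follows because in those three cases the transfers vanish.

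As the first step, we construct the classes $x_j$ from the action of a hyperbolic group on its variety of isotropic lines (for such coactions in the split case see~\cite{PS}). As the second step, we show that they generate: every isometry group is a retract of an open subset of a hyperbolic one. Next, we show that their square-free monomials are independent, by restricting to an anisotropic subgroup defined over a larger field. On that subgroup zero-cycles have a well-defined degree modulo $2$, as in \cite[Lemma~7.2]{KM}, and one can imitate the topological argument for compact groups \cite[Ch.~IV]{SE}.

Finally, we turn to inner type $\mathrm A$. We compute $\CH^*(PGL_1(A))/p$ for all $A$ and $p$ (Theorem~\ref{thm:pgl}), and extend the result of \cite{KM} from prime degree to prime index (Proposition~\ref{prop:sl}). We do not compute the Chow rings of the remaining classical groups. For spinor groups there is no formula like (*): already in dimension $6$ their Chow rings can fail to be finitely generated (Corollary~\ref{cor:spin}).

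Section~\ref{sec:cycles} collects the properties of $\Ch_D$. The classes $x_j$ are defined in Section~\ref{sec:classes}, and the main theorems are proved in Section~\ref{sec:main}. The last section deals with type $\mathrm A$.

\section{Cycles modulo transfers}\label{sec:cycles}

In this section we define the groups $\Ch_D$ and prove the lemmas which will give generators for them. We fix a field $k$, a prime $p$ and a division $k$-algebra $D$, not necessarily central, whose dimension $d$ is a power of $p$. We write $\Ch=\CH/p$.

\

\paragraph{\it Division points.}
An extension $K/k$ is called a \emph{division field} if $D_K=D\otimes_kK$ is a division algebra. A point of a $k$-scheme is a \emph{division point} if its residue field is a division field.

\begin{lem}\label{lem:coprime}
An extension $K'/K$ of degree prime to $p$ of a division field $K$ is a division field.
\end{lem}

\begin{proof}
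A right ideal $I\subseteq D_{K'}$ is a vector space over $D_K$. So $d$ divides $[K':K]\dim_{K'}I$, and $\dim_{K'}I$ is $0$ or $d$.
\end{proof}

\begin{dfn}
For a scheme $X$ of finite type over $k$, let $\Ch_D(X)$ be the quotient of $\Ch(X)$ by the classes of the subvarieties whose generic point is not a division point.
\end{dfn}

Let $S$ be the projective scheme of proper non-zero right ideals of $D$. It has a $K$-point if and only if $K$ is not a division field. By Lemma~\ref{lem:coprime},
\[
\Ch_D(X)=\operatorname{coker}\big(\Ch(X\times S)\to \Ch(X)\big).
\]
Hence $\Ch_D$ inherits from $\Ch$ proper push-forwards, flat pull-backs, extension of scalars, homotopy invariance and the localization sequence. On smooth varieties it inherits products and arbitrary pull-backs. We have $\Ch_D(\Spec k)=\F_p$, and $\Ch_D(X)=0$ if $X$ has no division points. Extensions of scalars of degree prime to $p$ are injective on $\Ch_D$. If $D=k$, then $\Ch_D=\Ch$.

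\

\paragraph{\it Generators.}
The first lemma is a standard argument of Leray--Hirsch type.

\begin{lem}\label{lem:fibre}
Let $f\colon Y\to X$ be a smooth morphism of smooth equidimensional varieties. Let $b_1,\ldots,b_r\in\Ch_D(Y)$ be classes whose restrictions span $\Ch_D(Y_x)$ for every division point $x\in X$. Then $\Ch_D(Y)=\sum_a b_a\cdot f^*\Ch_D(X)$.
\end{lem}

\begin{proof}
Let $Z\subseteq Y$ be a subvariety, $x$ the image of its generic point and $T$ the closure of $x$. We use induction on $\dim T$. If $x$ is not a division point, then $[Z]=0$. Otherwise, on the fibre $Y_x$ the class $[Z]$ agrees with a linear combination of the refined products $b_a\cdot[f^{-1}T]\in\Ch_D(f^{-1}T)$. By localization, the difference comes from $f^{-1}T'$ for a proper closed subset $T'\subset T$.
\end{proof}

\begin{lem}\label{lem:retract}
Let $Y\subseteq X$ be smooth varieties such that $Y$ is a retract of an open subset of $X$. Then restriction from $X$ to $Y$ is surjective on $\CH$ and on $\Ch_D$.
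\end{lem}

\begin{proof}
Restriction to an open subset is surjective, and so is restriction to a retract.
\end{proof}

\begin{lem}\label{lem:compare}
Suppose that $S$ has a closed point of degree $p$. Let $G$ be a smooth geometrically integral variety with $\CH(G_{k(s)})=\Z$ for every point $s\in S$. Then $\CH^j(G)=\Ch_D^j(G)$ for all $j>0$.
\end{lem}

\begin{proof}
By the same induction as in Lemma~\ref{lem:fibre}, the pull-back $\CH(S)\to\CH(G\times S)$ is surjective. So the image of the push-forward $\CH(G\times S)\to\CH(G)$ lies in $\CH^0(G)$. This image contains $p\CH(G)$, hence it is the kernel of $\CH(G)\to\Ch_D(G)$.
\end{proof}

\section{Primitive classes on isometry groups}\label{sec:classes}

In this section we construct the classes $x_j$ and show that they generate (Corollary~\ref{cor:span}).

\

\paragraph{\it Forms.}
Here and in Section~\ref{sec:main} we take $p=2$ and $\operatorname{char}k\ne2$. We assume that $D$ has an involution $a\mapsto\bar a$ and that $k$ is the field of its fixed central elements. The condition that $d$ be a power of $2$ is automatic for involutions of the first kind.

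We fix $\varepsilon=\pm1$. A \emph{form} is a non-degenerate $\varepsilon$-hermitian form $h$ on a right $D$-vector space $V$ of finite rank. We exclude alternating forms ($D=k$, $\varepsilon=-1$), whose groups are split. Then every form has an orthogonal basis. Witt's extension and cancellation theorems hold over every division field \cite[Ch.~7]{Sc}. Set
\[
e=\dim_k\{a\in D\mid \bar a=-\varepsilon a\}.
\]
Thus $0\le e<d$, and $e=0$ only for $D=k$. The isometry group $U(h)=U(V)$ of a form of rank $n$ is smooth of dimension $\binom n2d+ne$. For $D=k$ it is the full orthogonal group.

\

\paragraph{\it Isotropic lines.}
A vector $v$ of a $D$-space $M$, over any field extension, is \emph{unimodular} if $a\mapsto va$ is injective. Such vectors form an open subset of the affine space $M$. Its quotient by $GL_1(D)$ is the variety of lines $\PP_D(M)$. This is a generalized Severi--Brauer variety, or a Weil transfer of one, of dimension $(\operatorname{rk}M-1)d$.

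Let $\Ll$ be the tautological line and let $\eta$ be the top Chern class of the rank $d$ vector bundle $\Hom_D(\Ll,D)$. Then $\eta=[\PP_D(M')]$ for any $M'\subset M$ of corank one. All division points outside $\PP_D(M')$ lie in an affine space, namely that of the lines complementary to $M'$. By induction, the powers of $\eta$ span $\Ch_D(\PP_D(M))$.

Let $W$ be a hyperbolic space of rank $2N\ge2$ and let $E\subset W$ be a totally isotropic subspace of rank $N$. Let $X\subset\PP_D(W)$ be the variety of isotropic lines. The map $v\mapsto h(v,v)$ to the $(d-e)$-dimensional space of $\varepsilon$-symmetric elements is smooth at unimodular vectors. So $X$ is smooth and projective of dimension $2(N-1)d+e$. Set
\[
\lambda=[\PP_D(E)]\in\Ch_D^{(N-1)d+e}(X).
\]

\begin{lem}\label{lem:basis}
For every smooth variety $T$, the $\Ch_D(T)$-module $\Ch_D(T\times X)$ is free with basis $\eta^a$, $\lambda\eta^a$, where $0\le a<N$.
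\end{lem}

\begin{proof}
The lines which inject into $W/E$ form an open subset of $X$. A totally isotropic complement of $E$ makes it a vector bundle over $\PP_D(W/E)$. All other division points lie in $\PP_D(E)$. So the given classes span $\Ch_D(X_K)$ for every division field $K$, and they generate the module by Lemma~\ref{lem:fibre}.

We have $\deg(\eta^a\cdot\lambda\eta^b)=1$ for $a+b=N-1$, and $0$ otherwise. All powers of $\eta$ have degree $0$: if $e>0$, then $d$ does not divide $\dim X$, and if $e=0$, then $X$ is a quadric. Hence the intersection matrix of our classes is invertible. Multiplying a relation by each of them and pushing forward to $T$, we see that the relation is trivial.
\end{proof}

\paragraph{\it The classes $x_j$.}
Let $H=U(W)$ and let $\mu\colon H\times X\to X$ be the action. As $\Ll$ is equivariant, $\mu^*\eta=1\times\eta$. By Lemma~\ref{lem:basis} there are unique classes $x_j\in\Ch_D^{jd+e}(H)$, $0\le j<N$, such that
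\begin{equation}\label{eq:def}
\mu^*\lambda=1\times\lambda+\sum_{j=0}^{N-1}x_j\times\eta^{N-1-j}.
\end{equation}
Indeed, $\lambda\eta^a$ with $a>0$ cannot occur, by codimension. The coefficient of $\lambda$ is the push-forward of $\mu^*(\lambda\eta^{N-1})$ to $H$. It equals $1$ because $(g,\ell)\mapsto(g,g\ell)$ is an automorphism over $H$. We put $x_j=0$ for $j\ge N$.

Restricting \eqref{eq:def} to a rational point $\ell\in X$ outside $\PP_D(E)$ gives
\begin{equation}\label{eq:top}
x_{N-1}=\mu_\ell^*\lambda,\qquad\text{where }\mu_\ell(g)=g\ell.
\end{equation}

A class $x$ on a group $G$ is \emph{primitive} if its pull-back under the product $G\times G\to G$ is $x\times1+1\times x$. Such a class vanishes at the identity. Translation by a rational point adds a constant to it, and the constant is zero if the class has positive codimension. Conjugation by a rational point does not change it.

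\begin{lem}
The classes $x_j$ are primitive and do not depend on $E$.
\end{lem}

\begin{proof}
Pull $\lambda$ back along $(g,g',\ell)\mapsto(gg')\ell=g(g'\ell)$ in the two ways and compare the coefficients of $\eta^{N-1-j}$. This gives primitivity. By Witt's theorem, changing $E$ amounts to conjugating by an element of $H(k)$.
\end{proof}

\begin{lem}\label{lem:stable}
Let $W'$ be the orthogonal sum of $W$ and a hyperbolic plane. The class $x_j'$ of $U(W')$ restricts to the class $x_j$ of $U(W)$ for every $j\ge0$.
\end{lem}

\begin{proof}
Let $u$ be a non-zero isotropic vector of the plane and take $E'=E\oplus uD$. Write $X'$, $\lambda'$, $\mu'$ for the objects attached to $W'$. Let $B\subset X'$ be the closed set of lines in $u^\perp=W\oplus uD$ whose projection to $W$ is not injective. Its only division point is $uD$.

The lines of $X'\setminus B$ contained in $u^\perp$ form a closed subscheme $\iota\colon Z\hookrightarrow X'\setminus B$. The projection $\pi\colon Z\to X$ identifies $Z$ with the vector bundle $\Hom_D(\Ll,uD)$. So $Z$ is smooth of codimension $d$. It is the zero scheme of the section $h(u,-)$ of $\Hom_D(\Ll,D)$. Therefore
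\[
\iota_*\pi^*\eta^a=\eta^{a+1},\qquad \iota_*\pi^*\lambda=\lambda'\qquad\text{on }X'\setminus B.
\]
Both $\iota$ and $\pi$ are $H$-equivariant. Applying $\iota_*\pi^*$ to \eqref{eq:def} we get
\[
\mu'^*\lambda'=1\times\lambda'+\sum_{j=0}^{N-1}x_j\times\eta^{N-j}\qquad\text{on }H\times(X'\setminus B).
\]
Hence $\sum_{j=0}^N(x_j'|_H-x_j)\times\eta^{N-j}$ comes from $H\times B$. It is then a $\Ch_D(H)$-multiple of the point class $\lambda'\eta^N$. By Lemma~\ref{lem:basis} all its coefficients vanish.
\end{proof}

\begin{dfn}
For an arbitrary form $h$, choose an isometric embedding into a hyperbolic space $W$. Define $x_j\in\Ch_D^{jd+e}(U(h))$ by restriction from $U(W)$.
\end{dfn}

Two embeddings become conjugate after adding hyperbolic planes, so the choice does not matter. The classes $x_j$ are primitive. They are compatible with restriction to the group of a subform and with extension to a division field. For a finite set $I$ of indices we write $x_I=\prod_{j\in I}x_j$.

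\

\paragraph{\it Spanning.}
We begin with hyperbolic spaces.

\begin{lem}\label{lem:hyp}
If $W$ is hyperbolic of rank $2N$, then the $x_I$ with $I\subseteq\{0,\ldots,N-1\}$ span $\Ch_D(U(W))$.
\end{lem}

\begin{proof}
We use induction on $N$, over all division fields at once; the case $N=0$ is trivial. Let $C$ be the smooth variety of isotropic unimodular vectors of $W$. The vectors with unimodular image in $W/E$ form a vector bundle over an open subset of an affine space. All other division points lie in $C\cap E$, which is open in $E$. So $1$ and $[C\cap E]$ span $\Ch_D(C)$.

Choose $w\in C(k)$ outside $E$ and write $W$ as the orthogonal sum of a hyperbolic space $W_0$ and a hyperbolic plane containing $w$. As a variety, the stabilizer of $w$ is the product of $U(W_0)$ and an affine space of dimension $(2N-2)d+e$. Comparing dimensions, we see that the orbit map $f\colon U(W)\to C$ of $w$ is smooth. By \eqref{eq:top}, $f^*[C\cap E]=x_{N-1}$.

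By Witt's theorem, the fibre of $f$ over a division point is a translate of the stabilizer. Translation adds constants to the $x_j$, which preserves the span of the $x_I$ with $I\subseteq\{0,\ldots,N-2\}$. By Lemma~\ref{lem:stable} and induction, these monomials span $\Ch_D$ of the fibre. Now apply Lemma~\ref{lem:fibre}.
\end{proof}

\begin{lem}\label{lem:double}
For every form $h$, restriction from $U(h\perp-h)$ to $U(h)$ is surjective on $\CH$ and on $\Ch_D$.
\end{lem}

\begin{proof}
For $\gamma\in U(h\perp-h)$ write $\gamma(v,v)=(\alpha v,\beta v)$ with $\alpha,\beta\in\End_D(V)$. The diagonal of $V\oplus V$ is totally isotropic, so $h(\alpha v,\alpha v')=h(\beta v,\beta v')$. On the open set where $\beta$ is invertible, $\gamma\mapsto\alpha\beta^{-1}$ is therefore a retraction onto $U(h)$. Apply Lemma~\ref{lem:retract}.
\end{proof}

Let $i(h)$ be the largest Witt index of $h$ over a finite extension of odd degree.

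\begin{cor}\label{cor:span}
Let $h$ have rank $n$ and let $m=n-i(h)$. Then $x_j=0$ on $U(h)$ for $j\ge m$, and the $x_I$ with $I\subseteq\{0,\ldots,m-1\}$ span $\Ch_D(U(h))$.
\end{cor}

\begin{proof}
The vanishing can be checked after an extension of odd degree, so we may assume that $h$ has Witt index $i(h)$. Then $h$ embeds into $h\perp-h_{\mathrm{an}}$, which is hyperbolic of rank $2m$. The second claim follows from the first and from Lemmas~\ref{lem:hyp} and~\ref{lem:double}.
\end{proof}

\section{Chow rings of isometry groups}\label{sec:main}

In this section we determine the relations between the $x_j$. The outcome is Theorems~\ref{thm:main} and~\ref{thm:integral}.

\

\paragraph{\it The class of a point.}
Let $h$ be a form with an orthogonal basis $v_1,\ldots,v_n$, $n\ge 1$. Let $G_r\subseteq G=U(h)$ be the isometry group of the span of $v_1,\ldots,v_r$.

\begin{lem}\label{lem:point}
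We have $x_1\cdots x_{n-1}=[G_1]$, and $x_0x_1\cdots x_{n-1}$ is the class of a rational point.
\end{lem}

\begin{proof}
Apply \eqref{eq:top} to $h\perp-h$, with $E$ the diagonal and $\ell=(-v_n,v_n)D$. On $G$ the map $\mu_\ell$ factors as
\[
G\longrightarrow\Sigma=\{v\in V\mid h(v,v)=h(v_n,v_n)\}\longrightarrow X,
\]
where $g\mapsto gv_n$ and $v\mapsto(-v,v_n)D$. The variety $\Sigma$ is smooth of dimension $(n-1)d+e=\dim G-\dim G_{n-1}$, so the first map is smooth. The scheme-theoretic preimage of $\PP_D(E)$ in $\Sigma$ is the reduced point $-v_n$, which has the expected codimension. Hence $x_{n-1}$ is the class of the coset $\{g\mid gv_n=-v_n\}$ of $G_{n-1}$.

For $n=1$ this says that $x_0$ is the class of the point $-1$. For $n>1$ the class $x_{n-1}$ is invariant under translation, so $x_{n-1}=[G_{n-1}]$. We conclude by induction and the projection formula.
\end{proof}

\paragraph{\it Anisotropic forms.}
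We now use the degree of zero-cycles.

\begin{prop}\label{prop:aniso}
If $i(h)=0$, then the $x_I$ with $I\subseteq\{0,\ldots,n-1\}$ form a basis of $\Ch_D(G)$. Every primitive class is a linear combination of the $x_j$.
\end{prop}

\begin{proof}
Let $\overline G$ be the closure of $G$ in the projective space of the $k$-vector space $\End_D(V)\oplus k$. A point of $\overline G\setminus G$ is given by an endomorphism $g\ne0$ with totally isotropic image. Since $i(h)=0$, every closed point of $\overline G\setminus G$ has even degree. By Lemma~\ref{lem:coprime}, the same holds for closed points which are not division points. So for each $r$ there is a degree map $\deg\colon\Ch_D(G^r)\to\F_2$, zero on cycles of positive dimension and multiplicative on external products.

Let $y_j$ be the product of all $x_l$ with $l<n$ and $l\ne j$. Then
\begin{equation}\label{eq:dual}
\deg(x_ly_j)=\delta_{lj},\qquad\deg(y_j)=0.
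\end{equation}
The first formula follows from Lemma~\ref{lem:point}, as the $x_l$ have distinct codimensions. The second is clear unless $D=k$ and $j=0$, and then $y_0=[G_1]$ consists of two points.

For $I=\{j_1,\ldots,j_r\}$ with $r\ge1$, let $\nu\colon G^r\to G$ be the product map and set
\[
\varphi_I(a)=\deg\big(\nu^*(a)\cdot(y_{j_1}\times\cdots\times y_{j_r})\big).
\]
By primitivity, $\nu^*(x_J)$ is the sum of the $x_{J_1}\times\cdots\times x_{J_r}$ over all decompositions $J=J_1\sqcup\cdots\sqcup J_r$. By \eqref{eq:dual}, a term with an empty $J_s$ contributes nothing to $\varphi_I$. Hence
\[
\varphi_I(x_J)=\delta_{IJ}\qquad\text{whenever }|J|\le|I|.
\]
Thus, if $a=\sum c_Jx_J$ and $I\neq\emptyset$ has the largest cardinality among the sets with $c_I\ne0$, then $\varphi_I(a)\ne0$. As $1\ne0$, the $x_I$ are independent. They span by Corollary~\ref{cor:span}.

If $a$ is primitive, then $\varphi_I(a)=0$ for $|I|\ge2$, again by \eqref{eq:dual}. So only sets with at most one element occur in $a$. The constant term is zero because $a$ vanishes at the identity.
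\end{proof}

\begin{lem}\label{lem:generic}
Let $a\in D$ be a non-zero element with $\bar a=\varepsilon a$. If $i(h)=0$, then $i(h\perp\langle ta\rangle)=0$ over the rational function field $k(t)$.
\end{lem}

\begin{proof}
Let $K/k(t)$ have odd degree. The $t$-adic valuation has an extension to $K$ with odd ramification index and odd residue degree. Let $R$ be its ring and $\varpi$ a uniformizer. The \emph{order} of a non-zero $c\in D_K$ is the largest $s$ with $c\in\varpi^s(D\otimes R)$.

Over the residue field $D$ is a division algebra, and $h$ and $\langle a\rangle$ are anisotropic. So $h(v,v)$ and $\bar bab$ are non-zero of even order for all non-zero $v\in V_K$ and $b\in D_K$. Then $t\bar bab$ has odd order, and $h(v,v)+t\bar bab=0$ forces $v=0$ and $b=0$.
\end{proof}

\paragraph{\it Arbitrary forms.}
We can now prove the main result.

\begin{thm}\label{thm:main}
Let $h$ be a form of rank $n\ge1$ over $D$ and let $m=n-i(h)$. The monomials $x_I$ with $I\subseteq\{0,\ldots,m-1\}$ form an $\F_2$-basis of $\Ch_D(U(h))$. We have $x_j=0$ for $j\ge m$, and
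\[
x_j^2=\begin{cases}x_{2j}&\text{if }D=k,\\0&\text{otherwise.}\end{cases}
\]
\end{thm}

\begin{proof}
Put $i=i(h)$. Over some extension $k'/k$ of odd degree, $h$ is the sum of $i$ hyperbolic planes and a form $h_0$ with $i(h_0)=0$. A hyperbolic plane represents every $\varepsilon$-symmetric element. So over the division field $K=k'(t_1,\ldots,t_i)$ the form $h$ contains
\[
h'=h_0\perp\langle t_1a,\ldots,t_ia\rangle,
\]
with $a$ as in Lemma~\ref{lem:generic}. This form has rank $m$, and $i(h')=0$ by that lemma. By Corollary~\ref{cor:span} and Proposition~\ref{prop:aniso}, the restriction $\Ch_D(U(h))\to\Ch_D(U(h'))$ takes the spanning family $(x_I)$ to a basis. Hence this family is a basis and the restriction is an isomorphism.

The class $x_j^2$ is primitive. By Proposition~\ref{prop:aniso} applied to $h'$, it is either zero or equal to $x_l$ with $ld+e=2(jd+e)$. This equation forces $e=0$ and $l=2j$, which settles the case $D\ne k$.

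Let $D=k$. The class $x_0$ is a non-zero locally constant function vanishing at the identity. So it is the indicator of the non-identity component, and $x_0^2=x_0$. For $j>0$ it suffices to show that $x_j^2\ne0$ on the split group $O_{2N}$ for large $N$. Since $(1+x_0)x_j\ne0$, the class $x_j$ is non-zero on $SO_{2N}$. By \cite{Kac} (see also the table in \cite[\S4]{PSZ}), $\Ch^*(SO_{2N})$ is a polynomial ring modulo relations of codimension at least $N$. So $x_j^2\ne0$ for $N>2j$.
\end{proof}

\paragraph{\it Integral Chow rings.}
Let $\varepsilon=1$ and let $D$ be $k$, a quadratic field extension or a quaternion division algebra, with its standard involution. Then $(d,e)$ is $(1,0)$, $(2,1)$ or $(4,3)$. A form $h$ is isotropic if and only if the quadratic form $v\mapsto h(v,v)$ over $k$ is. By Springer's theorem on extensions of odd degree, $i(h)$ is therefore the Witt index of $h$. In the quaternion case we write $Sp(h)$ for $U(h)$.

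\begin{thm}\label{thm:integral}
The presentations \emph{(*)} hold for every form. Moreover, if $D$ is a quadratic extension, then $\CH^*(U(h))=\Z[x_0,\ldots,x_{m-1}]/(2x_j,\,x_j^2)$ with $|x_j|=2j+1$.
\end{thm}

\begin{proof}
We use the following facts on split groups \cite{Gr,Ma}: the Chow rings of $GL_n$, $SL_n$ and $Sp_{2n}$ equal $\Z$, and $2\CH^{>0}(SO_n)=0$.

Let $D=k$. By Lemma~\ref{lem:double}, $\CH^{>0}(O(q))$ is a quotient of $\CH^{>0}(O_{2n})$, so it is killed by $2$. It is thus given by Theorem~\ref{thm:main}. Passing to $SO(q)$ amounts to setting $x_0=0$.

In the other two cases $S$ is $\Spec D$ or a conic. Over the points of $S$ the group $U(h)$ becomes $GL_n$ or $Sp_{2n}$. So Lemma~\ref{lem:compare} and Theorem~\ref{thm:main} give the Chow rings of $U(h)$ and $Sp(h)$.

It remains to treat $SU(h)$. The product map $SU(h)\times G_1\to U(h)$ is an isomorphism of varieties. So restriction from $U(h)$ to $SU(h)$ is surjective. It kills $x_0$, since a simply connected semisimple group has trivial Picard group. For $j\ge1$ the class $x_j$ vanishes on $G_1$, so it corresponds to $x_j\times1$ on the product. Hence every relation between $x_1,\ldots,x_{m-1}$ on $SU(h)$ already holds on $U(h)$.
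\end{proof}

The form $h\perp-h_{\mathrm{an}}$ is hyperbolic and has the same invariant $m$ as $h$. This gives the following reformulation.

\begin{cor}
In the three cases above, the restriction $\CH^*(U(h\perp-h_{\mathrm{an}}))\to\CH^*(U(h))$ is an isomorphism.
\end{cor}

\begin{ex}
For every anisotropic quadratic form $q$ of dimension $n$ we get $\CH^*(SO(q))\simeq\CH^*(SO_{2n})$. For arbitrary $q$, the last non-zero Chow group of $SO(q)$ is in codimension $\binom m2$. In particular, the variety $SO(q)$ determines the Witt index of $q$. For a quaternion form of rank one we recover the case $p=2$ of \cite[Theorem~1.2]{KM}.
\end{ex}

\section{Groups of inner type A}

The purpose of this section is to apply the same methods to a central simple algebra $A$, and to show that (*) has no analogue for spinor groups. The field $k$ and the prime $p$ are again arbitrary.

\subsection{Adjoint groups}
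The group $PGL_1(A)$ is open in the projective space $\PP(A)$. Let $\xi$ be the restriction of the hyperplane class.

\begin{thm}\label{thm:pgl}
Let $p^s$ be the largest power of $p$ dividing $\deg A\cdot\ind A$. Then
\[
\CH^*(PGL_1(A))/p=\F_p[\xi]/(\xi^{p^s}).
\]
\end{thm}

\begin{proof}
The ring is generated by $\xi$. A simple $A$-module $M$ has dimension $\deg A\cdot\ind A=p^su$, with $u$ prime to $p$. On $PGL_1(A)$ the action of $A$ gives an isomorphism $\Os(-1)\otimes M\simeq\Os\otimes M$. Taking Chern classes we get $(1-\xi^{p^s})^u=1$, so $\xi^{p^s}=0$.

To show that $\xi^{p^s-1}\ne0$ we may extend scalars. After an extension of degree prime to $p$ we have $A=M_r(D)$ with $D$ a division algebra of degree $p^b$. Then $s=2b+c$, where $p^c$ is the largest power of $p$ dividing $r$. Over $k(t)$ the algebra $A$ contains $B=D\otimes_kk(t^{1/p^c})$, a division algebra of dimension $p^s$. By Lemma~\ref{lem:coprime} applied to $B$, every closed point of $\PP(B)$ outside $PGL_1(A)$ has degree divisible by $p$. So a rational point of $\PP(B)\cap PGL_1(A)$ has a non-zero class modulo $p$ on that variety. This class is the restriction of $\xi^{p^s-1}$.
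\end{proof}

\subsection{Algebras of prime index}
Let $D$ be a central division algebra of degree $p$. By \cite[Theorem~1.2 and Lemma~7.2]{KM},
\[
\CH^*(SL_1(D))=\Z[y]/(py,\,y^p),\qquad |y|=p+1,
\]
and $\CH_0(SL_1(D))=\Z/p$ is generated by the class of the identity. So $y^{p-1}$ stays non-zero, and $y$ stays a generator, over every division field.

\begin{prop}\label{prop:sl}
For every $r$, the restriction $\CH^*(SL_r(D))\to\CH^*(SL_1(D))$ to the last diagonal entry is an isomorphism.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:compare} we may replace $\CH$ by $\Ch_D$. The products of a lower unitriangular matrix, a diagonal matrix $\operatorname{diag}(a_1,\ldots,a_r)$ and an upper unitriangular matrix form an open subset of $SL_r(D)$. It retracts onto $SL_1(D)$ by $a_1\cdots a_r$. By Lemma~\ref{lem:retract} there are classes $b_0,\ldots,b_{p-1}$ restricting to $1,y,\ldots,y^{p-1}$. It suffices to show that they span.

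We use induction on $r$, over all division fields. For $r\ge2$ the first column defines a smooth map from $SL_r(D)$ to the open set of unimodular vectors of $D^r$. The stabilizer of the first basis vector is the product of $SL_{r-1}(D)$ and an affine space. The fibre over a division point is a translate of the stabilizer by a product of elementary matrices. Such a translation acts trivially on Chow groups, by homotopy invariance. So the $b_a$ span $\Ch_D$ of each of these fibres, and Lemma~\ref{lem:fibre} applies.
\end{proof}

\subsection{Spinor groups}
The proof of \cite[Lemma~7.2]{KM} uses the vanishing of the reduced Whitehead group $SK_1(D)$. In degree $p^2$ this group survives in the Chow ring.

\begin{prop}\label{prop:sk}
Let $A$ be a central division algebra of degree $p^2$ and let $G=SL_1(A)$. Sending a closed point $g$ to $\big(\deg g,\;N_{k(g)/k}[g]\big)$ defines a surjection
\[
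\CH_0(G)\longrightarrow\Z/p\oplus SK_1(A).
\]
\end{prop}

\begin{proof}
The images of the rational points generate the target, so we only have to check that the map is well defined. Let $C$ be the regular projective model of an integral closed curve in $G$. Let $g\in G(k(C))$ be the generic point and let $f\in k(C)^\times$. Call a closed point $c\in C$ \emph{finite} if $g\in A\otimes\Os_{C,c}$. We must show that
\begin{equation}\label{eq:rec}
\sum_{c\text{ finite}}v_c(f)\,\big(\deg c,\;N_{k(c)/k}[g(c)]\big)=0.
\end{equation}

Suppose that $c$ is not finite. The leading coefficient of $g$ at $c$ is a non-zero element of $A_{k(c)}$ of reduced norm zero. So $\ind A_{k(c)}$ divides $p$, and $p$ divides $\deg c$. Since $\operatorname{div}(f)$ has degree zero, the first component of \eqref{eq:rec} vanishes.

For the second component consider the product $\{g,f\}\in K_2(A_{k(C)})$ and its residues $\partial_c\{g,f\}\in K_1(A_{k(c)})$. The localization sequence \cite{Qu} for coherent $A\otimes\Os_C$-modules, followed by the push-forward to $\Spec k$, gives $\sum_cN_{k(c)/k}\,\partial_c\{g,f\}=0$. At a finite point the residue is $v_c(f)[g(c)]$, up to a sign independent of $c$. At any other point, Hensel's lemma shows that the index of $A$ over the completion of $k(C)$ divides $p$. Since $SK_1$ vanishes in square-free index \cite{Wa}, the class of $g$ is trivial over the completion, and the residue is zero.
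\end{proof}

\begin{cor}\label{cor:spin}
Let $q$ be an anisotropic quadratic form of dimension $6$ and trivial discriminant over a field $k$ of characteristic not $2$. There is an extension $K/k$ such that $q_K$ is anisotropic and $\CH_0(Spin(q_K))$ is not finitely generated.
\end{cor}

\begin{proof}
We have $G=Spin(q)=SL_1(A)$ for a biquaternion algebra $A$, which is a division algebra over exactly those fields where $q$ is anisotropic \cite[\S15--16]{KMRT}. Let $K$ be the union of the fields $k(G^r)$, and let $g_1,g_2,\ldots\in G(K)$ be the generic points of the factors. As $G^r$ is smooth and has a rational point, $q_K$ is anisotropic.

By \cite{Me}, the generic point $g$ of $G$ is non-trivial in $SK_1(A_{k(G)})$. So $[g]\ne[1]$ in $\CH_0(G_{k(G)})$ by Proposition~\ref{prop:sk}. Suppose that $[g_a]=[g_b]$ over $k(G^r)$ for some $a\ne b$. Extend the base field to $k(G)$ and specialize \cite[\S20.3]{Fu} to a point of $G^r$ with coordinates $g$ and $1$ in positions $a$ and $b$. This gives $[g]=[1]$, a contradiction. Hence $\CH_0(G_K)$ is infinite. It is killed by $4$, because $A$ has a splitting field of degree $4$. So it is not finitely generated.
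\end{proof}

\end{document}
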